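# Peierls estimates and the Einstein relation in percolation models with long-range correlations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Einstein relation for the biased random walk on the infinite cluster of random interlacements, of their vacant set, and of the level sets of the Gaussian free field on $\mathbb Z^d$, $d\ge4$, in the whole supercritical phase. Under a small bias $\lambda$, every limit point of $X_t/t$ equals $\Sigma\lambda+o(|\lambda|)$, where $\Sigma$ is the covariance of the unbiased walk. On three-dimensional interlacements the speed is known to vanish for arbitrarily weak bias.

The main tool is a decoupling inequality that needs neither monotonicity nor sprinkling. We show that random interlacements, like the free field, are hypercontractive across annuli. We deduce that for $d\ge4$ Peierls' argument applies to arbitrary unlikely local events. The method also gives the Einstein relation for uniformly elliptic conductances generated by these fields in every dimension $d\ge3$. An example shows that ergodicity alone is not enough.

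*MSC:* 60K37, 60K35. *Keywords:* percolation, biased random walk, Einstein relation, hypercontractivity, random interlacements, Gaussian free field.

## 1 Introduction

Barlow [Bar] proved Gaussian heat kernel bounds for the random walk on supercritical Bernoulli clusters. Sapozhnikov [Sap] obtained them for the strongly correlated models of [DRS], which include random interlacements, their vacant set, and the level sets of the Gaussian free field. So, without an external force, the walk on these clusters behaves on large scales as it does on the lattice.

The basic question about the walk under a force is whether its mobility in a weak field equals its diffusivity. This is the Einstein relation, and correlations can destroy it. Fribergh and Popov [FP] showed that on three-dimensional interlacements an arbitrarily weak field along a coordinate axis produces zero speed. They conjectured that for $d\ge4$ the speed is positive in weak fields.

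The method of [DRS, Sap] does not reach this question. It replaces independence by decoupling inequalities with sprinkling, and these apply only to monotone events. The events that govern a biased walk, such as the presence of a dead end or an atypical mean displacement in a box, are not monotone. In this paper we prove a decoupling inequality for arbitrary events at a fixed value of the parameter, and use it to establish the Einstein relation.

### 1.1 Biased random walks

Let $d\ge2$, let $|\cdot|$ be the supremum norm, and let $B(x,r)=\{y\in\mathbb Z^d:|x-y|\le r\}$. A *$*$-path* is a sequence in $\mathbb Z^d$ whose steps have norm at most $1$.

Put weights $\nu_{xy}=\nu_{yx}\in\{0\}\cup[1,\Lambda]$ on the nearest neighbor edges, and let $\mu_x=\sum_y\nu_{xy}$. Let $\mathcal S$ be the graph formed by the edges of positive weight. For $r\le\infty$, let $\mathcal S_r$ be the set of vertices whose component has $\ell^1$-diameter at least $r$. In site percolation, $\nu_{xy}$ is the indicator that $x$ and $y$ are both open.

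The walk $X$ with bias $\lambda\in\mathbb R^d$ has transition probabilities
$$\mathrm P^\lambda(x,y)=\frac{\nu_{xy}e^{\lambda\cdot(y-x)}}{\sum_{y'}\nu_{xy'}e^{\lambda\cdot(y'-x)}} .$$
We write $\mathrm P^\lambda_x$ and $\mathrm E^\lambda_x$ for its law and expectation when it starts at $x$. It is reversible, with edge weights $\nu_{xy}e^{\lambda\cdot(x+y)}$.

Suppose the weights are stationary and ergodic, with a unique infinite cluster. The unbiased walk on $\mathcal S_\infty$ then satisfies an averaged central limit theorem [KV, DFGW]. Denote its covariance matrix by $\Sigma$.

**Definition 1.1.** The *Einstein relation* holds if for every $\delta>0$ there is $\lambda_0>0$ with the following property. For each $\lambda$ with $0<|\lambda|\le\lambda_0$, almost every environment, and every $x\in\mathcal S_\infty$,
$$\limsup_{t\to\infty}\Big|\frac{X_t}{t}-\Sigma\lambda\Big|\le\delta|\lambda|\qquad \mathrm P_x^\lambda\text{-a.s.}$$

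When a limiting velocity exists, this says that it is differentiable at $0$ with derivative $\Sigma$.

Lebowitz and Rost [LR] proved a general weak form of the relation, at times of order $|\lambda|^{-2}$. The difficulty is to let $t\to\infty$ first. This was done in [KO, GMP, GGN] for uniformly elliptic media that are independent or have finite range of dependence, and the result for diffusions was made quantitative in [BX]. One-dimensional models are treated in [FS, GMM]. On Bernoulli clusters, the transition from positive to zero speed was established in [BGP, Sz03, FH]. We know of no earlier proof of the Einstein relation for a static medium with non-summable correlations in dimension $d\ge2$.

### 1.2 The model

The weights are random variables on a probability space with law $\mathbb P$. The space carries $\sigma$-algebras $\mathcal F_B$, indexed by boxes and increasing in $B$, such that the weights of the edges inside $B$ are $\mathcal F_B$-measurable. We write $\|\cdot\|_p$ for the norm in $L^p(\mathbb P)$.

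#### 1.2.1 Assumptions

Let $\mathcal U(x,r)$ be the event that $\mathcal S_{r/2}\cap B(x,r/2)\ne\emptyset$ and any two vertices of $\mathcal S_{r/10}\cap B(x,r)$ are connected in $\mathcal S\cap B(x,2r)$.

**E** *(Ergodicity).* The law of the weights is invariant and ergodic under the group of lattice shifts.

**S** *(Local uniqueness).* $\mathbb P[\mathcal U(0,r)]\to1$ as $r\to\infty$.

**R** *(Regularity).* Almost surely $\mathcal S_\infty$ is non-empty and connected. There are a constant $C_0$ and random variables $R(x)$ such that $\sup_x\mathbb P[R(x)>r]$ decays faster than any power of $r$, and the following holds for $x\in\mathcal S_\infty$, integers $t,r\ge R(x)$, all $y$, and all functions $f$:
$$\mathrm P^0_x[X_t=y]\le C_0t^{-d/2}e^{-|x-y|^2/(C_0t)},\tag{1.1}$$
$$|\mathcal S_\infty\cap B(x,r)|\ge \frac{r^d}{C_0},\qquad \min_a\sum_{\mathcal S_\infty\cap B(x,r)}(f-a)^2\le C_0r^2\sum|\nabla f|^2 .\tag{1.2}$$
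The last sum runs over the edges of $\mathcal S_\infty\cap B(x,C_0r)$.

**H($\kappa$)** *(Hypercontractivity).* There are constants $p\ge1$, $K_0$, $C_1$ and $c_1>0$ with the following property. For all integers $K\ge K_0$ and $r\ge1$, one can assign to every $\mathcal F_{B(x,r)}$-measurable $f$ with values in $[0,1]$ an $\mathcal F_{B(x,Kr)}$-measurable $\bar f$ with values in $[0,1]$, so that

- (a) $\mathbb E\prod_if_i=\mathbb E\prod_i\bar f_i$ whenever the centers $x_i$ of the boxes are at mutual distance at least $3Kr$;
- (b) $\|\bar f\|_{K^\kappa}\le C_1\|f\|_p+e^{-c_1r^\kappa}$.

One should think of $\bar f$ as the conditional expectation of $f$ given the exterior of the large box. Then (a) is a spatial Markov property. Part (b) says that an unlikely event remains unlikely under this conditioning, except with a much smaller probability.

Note that (1.1) forces $\Sigma$ to be non-degenerate.

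#### 1.2.2 Examples

1. Weights with finite range of dependence satisfy H($\kappa$) for every $\kappa$, with $\bar f=\mathbb Ef$.
2. The Gaussian free field $\varphi$ on $\mathbb Z^d$, $d\ge3$. Here $\mathcal F_B=\sigma(\varphi_x:x\in B)$. The level set $\{\varphi\ge h\}$ percolates for $h<h_*$.
3. Random interlacements at level $u>0$ on $\mathbb Z^d$, $d\ge3$ [Sz10]. Here $\mathcal F_B$ is generated by the unordered collection, with multiplicities, of the maximal segments of trajectories inside $B$. The trace $\mathcal I^u$ percolates for all $u>0$, and its complement $\mathcal V^u$ percolates for $u<u_*$.

In the last two examples, correlations decay like $|x|^{2-d}$.

#### 1.2.3 Known results

**Theorem 1.2** ([Sap]). *Site percolation measures from a family satisfying the axioms P1–P3 and S1–S2 of [DRS] satisfy E, S and R.*

Indeed, E and S are contained in P1 and S1, and (1.1) is [Sap, Theorem 1.15]. By [Sap, Theorem 1.10], $\mathcal S_\infty\cap B(x,r)$ lies in an intrinsic ball of radius $Cr$, so (1.2) follows from [Sap, Theorem 1.13].

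These axioms hold for $\mathcal I^u$ with $u>0$, for $\{\varphi\ge h\}$ with $h<h_*$, and for $\mathcal V^u$ with $u<u_*$. See [DRS, Section 2], together with [DGRS] and [GRSh] for S1 up to the critical point in the last two cases.

If all weights are at least $1$, we call the model *uniformly elliptic*. Then S is trivial, and R holds with $R(x)=1$ by the classical Gaussian upper bound [HS] and the Poincaré inequality on boxes.

### 1.3 Main results

**Theorem 1.3.** *The Einstein relation holds in each of the following cases.*

- *(i) E, S, R, and H($\kappa$) for some $\kappa>1$, are satisfied.*
- *(ii) The model is uniformly elliptic and satisfies E, and H($\kappa$) for some $\kappa>0$.*

**Theorem 1.4.** *Let $d\ge3$. The Gaussian free field, and random interlacements at any level, satisfy H($\kappa$) for every $\kappa\in(0,d-2)$.*

Together with Theorem 1.2, these give the following.

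**Corollary 1.5.** *For $d\ge4$, the Einstein relation holds on the infinite cluster of $\mathcal I^u$ for all $u>0$, of $\mathcal V^u$ for all $u<u_*$, and of $\{\varphi\ge h\}$ for all $h<h_*$. In particular, $\liminf_t\lambda\cdot X_t/t>0$ almost surely for all small $\lambda\neq0$.*

*For $d\ge3$, it holds for the weights $\nu_{xy}=F(\varphi_x,\varphi_y)$, where $F$ is any symmetric measurable function with values in $[1,\Lambda]$. The same is true with the occupation times of random interlacements in place of $\varphi$.*

The next theorem explains the condition $\kappa>1$. Call events $(A_z)_{z\in\mathbb Z^d}$ an *$(r,\epsilon)$-family* if
$$A_z\in\mathcal F_{B(rz,4r)},\qquad \mathbb P[A_z]\le\epsilon,\qquad \epsilon\ge e^{-c_1r^\kappa}.$$
Call the site $z$ *bad* if $A_z$ occurs. Nothing else is assumed about the events.

**Theorem 1.6** (Peierls estimate). *Assume H($\kappa$) with $\kappa>1$. There are $C,c>0$ such that for every $(r,\epsilon)$-family, every $z$, and every $n\ge1$,*
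$$\mathbb P[\text{a $*$-path of bad sites leads from $z$ to distance $n$ from $z$}]\le(C\epsilon)^{cn}.$$

Some assumption beyond ergodicity is needed in Theorem 1.3, even without traps.

**Proposition 1.7.** *There is a stationary, ergodic, uniformly elliptic model on $\mathbb Z^2$ for which the Einstein relation fails.*

**Remark 1.8.**

1. We control all limit points of $X_t/t$. We do not prove that $X_t/t$ converges in the correlated models, and we obtain no rate in $\lambda$.
2. Three-dimensional interlacements satisfy H($\kappa$) for every $\kappa<1$. There Theorem 1.6 fails, because a tube of length $n$ and fixed width is vacant with probability at least $e^{-Cn/\log n}$. The zero speed result of [FP] is caused by tubes of this kind. We do not treat the clusters of $\mathcal V^u$ and $\{\varphi\ge h\}$ in $d=3$.
3. Exponential decay in $d\ge4$ was proved for monotone crossing events, with sprinkling, in [PT, PR]. Specific non-monotone events were handled by arguments tailored to them in [GRSe, GRSh, Pre]; our Corollary 2.2 overlaps with those results. For arbitrary events of interlacements, the known estimates are covariance bounds [Sz10, dBGP]. Their additive errors are too large for renormalization with a bounded ratio of scales.

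### 1.4 Some words about the proofs

We observe the walk on the spatial scale $L\approx1/|\lambda|$. The argument of Lebowitz and Rost gives the correct mean displacement over $L^2$ steps from most starting points. The heat kernel bound (1.1) extends this to all starting points in most boxes.

It remains to show that the walk spends little time in the other boxes. We use no regeneration times. Instead, we bound the expected number of visits to each box by electrical methods, and sum these bounds along the *worst possible* path of boxes. This is a greedy lattice animal problem in the sense of [CGGK]. As in [BGP, Sz03, FH], a dead end of depth $s$ costs a factor $e^{C|\lambda|s}$. We therefore need exponential tails for dead ends, which Theorem 1.6 provides.

For Theorem 1.6, we apply H($\kappa$) to many boxes at once. Each application multiplies the size of the boxes by $K$ and gains a factor of order $K^\kappa$ in integrability. Along a one-dimensional set, Hölder's inequality separates the enlarged boxes again at the price of a factor close to $K$. If $\kappa>1$, this can be repeated indefinitely.

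The combination of the Markov property with Nelson's hypercontractivity [Nel] goes back to the checkerboard estimate of Guerra, Rosen and Simon [GuRS] for the massive free field. Related mixing conditions appear in [CK]. The dyadic coarse graining of paths is modeled on [Sz12, PT, Rat, GRSe].

Poisson measures are not hypercontractive, so Nelson's theorem has no direct counterpart for interlacements. We prove hypercontractivity for a single trajectory, tensorize, and treat the number of trajectories separately.

### 1.5 Structure of the paper

Section 2 derives the consequences of H($\kappa$), including Theorem 1.6. Section 3 studies the biased walk in a box. Theorem 1.3 is proved in Section 4, Theorem 1.4 in Section 5, and Proposition 1.7 in the appendix.

Constants $c,C$ may change from line to line. They may depend on the model, but never on $\lambda$.

## 2 Peierls estimates

Throughout this section we assume H($\kappa$).

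### 2.1 Sparse sets

Fix $K\ge K_0$ such that $b=\lfloor K^\kappa/p\rfloor\ge2$. We define *$r$-sparse* subsets of $\mathbb Z^d$ inductively. Singletons are $r$-sparse for every $r$. A set is also $r$-sparse if its points are at mutual distance at least $3Kr$ and it is a disjoint union of at most $b$ sets that are $Kr$-sparse.

**Proposition 2.1.** *Let $\mathcal X$ be $r$-sparse and $\epsilon\ge e^{-c_1r^\kappa}$. For $x\in\mathcal X$, let $f_x\in[0,1]$ be $\mathcal F_{B(x,r)}$-measurable with $\|f_x\|_p\le\epsilon$. Then, with $C_2=(C_1+1)^2$,*
$$\mathbb E\prod_{x\in\mathcal X}f_x\le(C_2\epsilon)^{|\mathcal X|}.$$

*Proof.* We follow the inductive definition. The claim is clear for singletons. Otherwise, let $\mathcal X_i$ be the $Kr$-sparse parts of $\mathcal X$. By H(a) and Hölder's inequality,
$$\mathbb E\prod_{x\in\mathcal X}f_x=\mathbb E\prod_{x\in\mathcal X}\bar f_x\le\prod_i\Big(\mathbb E\prod_{x\in\mathcal X_i}\bar f_x^{\,b}\Big)^{1/b}.$$
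Since $bp\le K^\kappa$, H(b) gives $\|\bar f_x^{\,b}\|_p\le\epsilon':=((C_1+1)\epsilon)^b$. Also $\epsilon'\ge e^{-c_1(Kr)^\kappa}$. By induction, the right side is at most
$$(C_2\epsilon')^{|\mathcal X|/b}=\big(C_2^{1/b}(C_1+1)\epsilon\big)^{|\mathcal X|}\le(C_2\epsilon)^{|\mathcal X|}.\qquad\square$$

In particular, for an $(r,\epsilon)$-family and a set $\mathcal X$ such that $r\mathcal X$ is $4r$-sparse,
$$\mathbb P[\text{all sites of $\mathcal X$ are bad}]\le(C_2\epsilon^{1/p})^{|\mathcal X|}.\tag{2.1}$$

### 2.2 Proof of Theorem 1.6

Choose $\gamma\in(1/\kappa,1)$. Take $K$ so large that some integer $t$ satisfies $K\le2^{\gamma t}$ and $2^t\le b$. Put
$$g_j=\lceil12K2^{\gamma j}\rceil,\qquad \ell_0=0,\qquad \ell_{j+1}=2\ell_j+g_j .$$
Since $\gamma<1$, we have $\ell_j\le C2^j$.

The $0$-set at $x$ is $\{x\}$. A $(j+1)$-set at $x$ is a subset of $B(x,\ell_{j+1})$ that is the union of a $j$-set at $x$ and a $j$-set at some $y$ with $|y-x|=\ell_{j+1}$. Its two halves are at distance at least $g_j$ from each other.

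A $*$-path from $x$, stopped when it first reaches distance $\ell_j$ from $x$, contains a $j$-set at $x$. This follows by induction, applied to the beginning of the path and to the beginning of its reversal.

If $a_j$ is the number of $j$-sets at $x$, then $a_{j+1}\le(2\ell_{j+1}+1)^da_j^2$. Hence $a_k\le C^{2^k}$.

Let $\mathcal X$ be a $k$-set. Label each of its $2^k$ points by $(\sigma_0,\dots,\sigma_{k-1})\in\{0,1\}^k$, where $\sigma_j$ records the half of its $(j+1)$-set in which it lies. Distinct points whose labels agree in the first $it$ places are at distance at least $g_{it}\ge12K^{i+1}$. Each such class splits into at most $2^t\le b$ classes according to the next $t$ places. Therefore $r\mathcal X$ is $4r$-sparse.

Choose $k$ with $\ell_k\le n<\ell_{k+1}$, so that $2^k\ge cn$. By (2.1), the probability in the theorem is at most $(C\epsilon^{1/p})^{2^k}$. This implies the claim. $\square$

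### 2.3 Local uniqueness

**Corollary 2.2.** *Under E, S and H($\kappa$) with $\kappa>1$, we have $\mathbb P[\mathcal U(0,N)^c]\le Ce^{-cN}$.*

*Proof.* Call $z$ bad if $\mathcal U(rz,2r)$ fails, and good otherwise. Fix $r$ so large that Theorem 1.6 gives exponential decay.

If $z,z'$ are good neighbors, then $\mathcal S_r\cap B(rz',r)$ is non-empty and lies in $B(rz,2r)$. So, along a path of good sites, all vertices of $\mathcal S_{r/5}$ in the boxes $B(rz,2r)$ are connected within the union of the boxes $B(rz,4r)$.

Let $n=N/r$ be large and $G=B(0,3n/2)$. Outside an event of probability $Ce^{-cN}$, every $*$-connected set of bad sites in $G$ has diameter less than $n/(30d)$. In that case, any two connected subsets of $G$ of diameter at least $n/(30d)$ are joined by a path of good sites in $G$. Otherwise they would be separated in $G$ by a $*$-connected set of bad sites, by the standard duality ([DP, Lemma 2.1], [Tim]). But such a set lies in a small rectangle whose complement in $G$ is connected and meets both subsets.

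Applying this to $B(0,n/4)$ and the boundary of $G$ shows that $\mathcal S_{N/2}$ meets $B(0,N/2)$. Next, let $y,y'\in\mathcal S_{N/10}\cap B(0,N)$. From each of them take an open path, stopped at distance $\lfloor N/(20d)\rfloor$. The images of these paths under $v\mapsto\lfloor v/r\rfloor$ are joined by a good path in $G$. Hence $y$ and $y'$ are connected in $B(0,2N)$. $\square$

### 2.4 Bad sites along arbitrary paths

The next lemma holds for every $\kappa>0$.

**Lemma 2.3.** *There are $\chi>0$ and $C$ such that for every $(r,\epsilon)$-family there are random variables $Z(y)$, $y\in\mathbb Z^d$, with $\|Z(y)\|_{4d}\le C\epsilon^\chi$ and the following property. Every $*$-path of $m\ge1$ steps from $y$ contains at most $C\epsilon^\chi m+Z(y)$ distinct bad sites.*

*Proof.* We may assume that $\epsilon$ is small. Choose $K$ with $b\ge4dp$, and put $\beta=1/(32dp)$. Define
$$\epsilon_0=\epsilon,\quad \epsilon_{k+1}=\epsilon_k^{2d},\quad l_k=\lfloor\epsilon_k^{-\beta}\rfloor,\quad N_0=1,\quad N_{k+1}=l_kN_k .$$
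Then $N_k\le\epsilon_k^{-\beta/(2d-1)}$, and so
$$N_{k+1}\le\epsilon_k^{-2\beta},\qquad N_k^d/N_{k+1}\le2\epsilon_k^{\beta/2}.\tag{2.2}$$

The $k$-blocks are the sets $N_kz+[0,N_k)^d$, $z\in\mathbb Z^d$. Call a $(k+1)$-block bad if it contains $b$ bad $k$-blocks whose indices $z$ are at mutual distance at least $12K$.

We claim that the bad $k$-blocks form an $(rN_k,\epsilon_k)$-family. Measurability is clear. Given the claim for $k$, (2.1) bounds the probability that a $(k+1)$-block is bad by
$$(l_k^dC_2\epsilon_k^{1/p})^b\le\epsilon_k^{b/(2p)}\le\epsilon_{k+1}.$$
The required lower bound on $\epsilon_{k+1}$ holds because $l_k^\kappa\ge2d$.

Set
$$Z(y)=\sum_kN_{k+1}\mathbf 1\{\text{a bad $k$-block meets }B(y,N_{k+1})\}.$$
By (2.2),
$$\|Z(y)\|_{4d}\le\sum_kN_{k+1}(Cl_k^d\epsilon_k)^{1/(4d)}\le C\epsilon^{1/(8d)}.$$

Consider a path of $m$ steps from $y$, with $N_k\le m<N_{k+1}$. If it meets a bad $k$-block, then it has at most $Z(y)$ sites altogether. Otherwise, each of its bad sites lies, for some $j<k$, in a bad $j$-block whose $(j+1)$-block is not bad. Such a $(j+1)$-block contains at most $b(24K)^d$ bad $j$-blocks. The path meets at most $Cm/N_{j+1}$ blocks of level $j+1$. So it has at most
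$$Cm\sum_jN_j^d/N_{j+1}\le C\epsilon^{\beta/2}m$$
bad sites. $\square$

## 3 Properties of the biased walk in a box

In this section and the next we work under the hypotheses of Theorem 1.3. Fix $\delta\in(0,1/10)$. An integer $M=M(\delta)\ge2$ will be chosen in Lemma 3.3. Constants written $C_M$ may depend on $M$, and $\lambda\ne0$ is small depending on $M$. Put
$$L=\lceil1/|\lambda|\rceil,\qquad r=ML,\qquad Q_z=rz+[0,r)^d,$$
$$\tau=L^2\wedge\min\{t:|X_t-X_0|\ge r\}.$$
Let $e$ be a signed coordinate vector with $\lambda\cdot e=|\lambda|$.

Let $\zeta_\lambda(x)=\sum_y\mathrm P^0(x,y)e^{\lambda\cdot(y-x)}$. On the first $L^2$ steps, the density of $\mathrm P_x^\lambda$ with respect to $\mathrm P^0_x$ is
$$\prod_{t<L^2}\frac{e^{\lambda\cdot(X_{t+1}-X_t)}}{\zeta_\lambda(X_t)}.$$
Since $\zeta_{2\lambda}/\zeta_\lambda^2\le e^{C|\lambda|^2}$, this density has bounded second moment. Hence, for any function $G$ of the first $L^2$ steps,
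$$\mathrm E_x^\lambda|G|\le C(\mathrm E_x^0|G|^2)^{1/2}.\tag{3.1}$$

### 3.1 Regular boxes

For finitely supported $f$, write
$$\mathcal E_x(f)=\sum_{\{y,y'\}}\nu_{yy'}e^{\lambda\cdot(y+y'-2x)}(f(y)-f(y'))^2 .$$

**Lemma 3.1.** *Let $s\ge L$ be an integer and $s_j=s+\lfloor j/(4d)\rfloor$. Suppose that $x\in\mathcal S_{s/10}$ and that $\mathcal U(x+je,s_j)$ occurs for all $j\ge0$. Then $x\in\mathcal S_\infty$, and*
$$f(x)^2\le Cs^{d+1}e^{4d|\lambda|s}\,\mathcal E_x(f).$$

*Proof.* Choose $y_j\in\mathcal S_{s_j/2}\cap B(x+je,s_j/2)$. Then $x$ is connected to $y_0$ in $B(x,2s)$, and $y_j$ is connected to $y_{j+1}$ in $B(x+je,2s_j)$. So the union of these boxes contains an infinite self-avoiding open path from $x$.

In the $j$-th box, $\lambda\cdot(y-x)\ge|\lambda|(j/2-2ds)$. The sum of the reciprocals of the weights of $\mathcal E_x$ along the path is therefore at most
$$C\sum_js_j^de^{-|\lambda|j+4d|\lambda|s}\le Cs^{d+1}e^{4d|\lambda|s}.$$
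Apply the Cauchy–Schwarz inequality along the path. $\square$

**Definition 3.2.** For integers $s\ge L$, let $D_s(z)$ be the event that $\mathcal U(y,s)$ fails for some $y\in B(rz,s^3)$.

Let $D_*(z)$ be the event that, for some $x\in\mathcal S_L\cap B(rz,L^3/4)$, one of the following happens:

- (1.1) fails at some time in $[L,L^2]$;
- (1.2), with $\mathcal S_L$ in place of $\mathcal S_\infty$, fails for some radius in $[L,L^2]$.

The box $Q_z$ is *regular* if none of the events $D_*(z)$ and $D_s(z)$, $s\ge L$, occurs.

We have $D_s(z)\in\mathcal F_{B(rz,2s^3)}$ and $D_*(z)\in\mathcal F_{B(rz,L^3/2)}$. In the uniformly elliptic case all these events are empty. They are the only place where we use $\kappa>1$.

If no $D_{s'}(z)$ with $s'\ge s$ occurs, then Lemma 3.1 applies to every $x\in\mathcal S_{s/10}\cap B(rz,s^3/2)$. In particular, if no $D_s(z)$ occurs at all, then $\mathcal S_{L/10}$, $\mathcal S_L$ and $\mathcal S_\infty$ agree on $B(rz,L^3/2)$. By Corollary 2.2 and R, it follows that
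$$\mathbb P[D_s(z)]\le Ce^{-cs},\qquad \mathbb P[D_*(z)]=O(L^{-k})\quad\text{for every }k.\tag{3.2}$$

**Lemma 3.3.** *One can choose $M=M(\delta)$ so that, for every regular $Q_z$ and every $x\in\mathcal S_\infty\cap Q_z$,*
$$\mathrm P_x^\lambda[\tau<L^2]\le\delta,\qquad \mathrm E_x^\lambda|X_{L^2}-X_\tau|\le\delta L/3 .$$

*Proof.* Let $y\in\mathcal S_\infty\cap B(x,r)$ and $t\le L^2$. Then $\mathrm P_y^0[|X_t-y|\ge r/2]\le Ce^{-cM^2}$. This follows from (1.1) if $t\ge L$, and the probability is zero if $t<L$.

On $\{\tau<L^2\}$, one of $|X_{L^2}-x|$ and $|X_{L^2}-X_\tau|$ is at least $r/2$. The strong Markov property gives $\mathrm P^0_x[\tau<L^2]\le Ce^{-cM^2}$. Also $\mathrm E_x^0|X_{L^2}-x|^4\le CL^4$ by (1.1). By (3.1) and Cauchy–Schwarz, the two quantities in the lemma are at most $Ce^{-cM^2}$ and $CMLe^{-cM^2}$, respectively. $\square$

### 3.2 Mean displacement

Let $\mathbb P_*$ be the probability measure with density proportional to $\mu_0\mathbf 1\{0\in\mathcal S_\infty\}$ with respect to $\mathbb P$. The next lemma is a version of the theorem of [LR].

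**Lemma 3.4.** *As $\lambda\to0$, uniformly in $t\le L^2$, we have $\mathbb E_*\big|\mathrm E_0^\lambda X_t-t\Sigma\lambda\big|^2=o(L^2)$.*

*Proof.* We use the standard corrector construction [KV, DFGW]. Under $\mathbb P_*$, the environment seen from the unbiased walk is stationary, reversible and ergodic. There is a stationary, antisymmetric, square integrable $\mathbb R^d$-valued field $\psi$ on the edges of $\mathcal S_\infty$ such that:

- $\sum_y\mathrm P^0(x,y)\psi(x,y)=0$;
- the martingale $\mathcal M_t=\sum_{s<t}\psi(X_s,X_{s+1})$ satisfies $\mathbb E_*\mathrm E_0^0|X_t-\mathcal M_t|^2=o(t)$;
- the matrix $F(x)=\sum_y\mathrm P^0(x,y)\psi(x,y)(y-x)^{T}$ satisfies $\mathbb E_*F(0)=\Sigma$.

The last identity expresses the orthogonality of $\psi$ to the gradient of the corrector.

By (3.1), we may replace $X_t$ by $\mathcal M_t$ in the lemma. Expanding in $\lambda$ gives
$$\sum_y\mathrm P^\lambda(x,y)\psi(x,y)=F(x)\lambda+O(|\lambda|^2\Psi(x)),\qquad \Psi(x)=\sum_y\mathrm P^0(x,y)|\psi(x,y)| .$$
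We sum this along the biased walk and use (3.1) again:
$$\mathbb E_*\big|\mathrm E_0^\lambda\mathcal M_t-t\Sigma\lambda\big|^2\le C|\lambda|^2\,\mathbb E_*\mathrm E_0^0\Big|\sum_{s<t}(F(X_s)-\Sigma)\Big|^2+C|\lambda|^4t^2 .$$
By the mean ergodic theorem, the right side is $o(L^2)$ uniformly in $t\le L^2$. $\square$

Call $Q_z$ *good* if every $x\in\mathcal S_L\cap Q_z$ satisfies
$$\big|\mathrm E_x^\lambda[X_\tau-x]-L^2\Sigma\lambda\big|\le\delta L,\qquad \mathrm P_x^\lambda[\tau<L^2]\le\delta.\tag{3.3}$$
This event belongs to $\mathcal F_{B(rz,4r)}$.

**Proposition 3.5.** $\mathbb P[Q_0\text{ is good}]\to1$ *as $\lambda\to0$.*

*Proof.* By (3.2), we may assume that $Q_0$ is regular. By Lemma 3.3, it suffices to bound $|\mathrm E_x^\lambda[X_{L^2}-x]-L^2\Sigma\lambda|$ by $2\delta L/3$ for all $x\in\mathcal S_\infty\cap Q_0$.

Let $t=\lceil\eta L^2\rceil$ with $\eta>0$ small, and put
$$\Delta(y)=\mathrm E_y^\lambda[X_{L^2-t}-y]-(L^2-t)\Sigma\lambda .$$
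The Markov property gives
$$\mathrm E_x^\lambda[X_{L^2}-x]-L^2\Sigma\lambda=\big(\mathrm E_x^\lambda[X_t-x]-t\Sigma\lambda\big)+\mathrm E_x^\lambda\Delta(X_t).$$
By (3.1) and (1.1), the first term is at most $C\sqrt\eta\,L$. We fix $\eta$ so that this is at most $\delta L/3$.

By the same two estimates, simultaneously for all $x\in\mathcal S_\infty\cap Q_0$,
$$|\mathrm E_x^\lambda\Delta(X_t)|^2\le C(\eta,M)L^{-d}\sum_{y\in\mathcal S_\infty}e^{-c|y|^2/L^2}|\Delta(y)|^2 .$$
The right side has expectation $o(L^2)$, by stationarity and Lemma 3.4. Markov's inequality completes the proof. $\square$

### 3.3 Number of visits

Let $\tau_0=0$, let $\tau_1=\tau,\tau_2,\dots$ be the successive iterates of $\tau$, and put $Y_j=X_{\tau_j}$. Then $Y$ is a Markov chain, and the indices of the boxes containing $Y_0,Y_1,\dots$ form a $*$-path. Let
$$W_z=\max_{x\in\mathcal S_\infty\cap Q_z}\mathrm E_x^\lambda\,\#\{j\ge0:Y_j\in Q_z\},$$
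with $W_z=0$ if the set is empty.

**Proposition 3.6.** *Almost surely,*
$$W_z\le C_M\Big(1+L^{2d+1}\mathbf 1_{D_*(z)}+\sum_{s\ge L}s^{2d+1}e^{4d|\lambda|s}\mathbf 1_{D_s(z)}\Big).$$

*Proof.* We use the following fact twice. Let $A\subset\mathcal S_\infty\cap B(x,2r)$, and let $T_A$ be the total time that $X$ spends in $A$. Then
$$\sum_Af^2\le\Theta\,\mathcal E_x(f)\ \text{ for all }f\quad\Longrightarrow\quad\sum_{y\in A}\mathrm E_y^\lambda T_A\le C_M\Theta|A|.\tag{3.4}$$
To see this, let $g(y)$ be the expected time in $A$ before the exit from a large finite set. Then $(I-\mathrm P^\lambda)g=\mathbf 1_A$ on that set. So $\mathcal E_x(g)$ is comparable to $\sum_Ag$, with constants depending on $M$. Since $\sum_Ag\le(|A|\,\Theta\,\mathcal E_x(g))^{1/2}$, (3.4) follows by letting the finite set grow.

*Irregular boxes.* Let $s\ge L$ be minimal such that no $D_{s'}(z)$ with $s'\ge s$ occurs. Apply Lemma 3.1 and (3.4) with $A=\{y\}$, and sum over $y\in\mathcal S_\infty\cap Q_z$. This gives
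$$W_z\le C_Mr^ds^{d+1}e^{4d|\lambda|s}.$$
If $s>L$, then $D_{s-1}(z)$ occurs. If $s=L$ and $Q_z$ is not regular, then $D_*(z)$ occurs. This proves the bound for irregular boxes.

*Regular boxes: a Hardy inequality.* Write $\mathcal E=\mathcal E_{rz}$ and $A=\mathcal S_\infty\cap B(rz,2r)$. For $0\le i\le L$, choose $y_i\in\mathcal S_\infty\cap B(rz+iLe,L)$. Let $a_i$ be the average of $f$ over $B_i=\mathcal S_\infty\cap B(y_i,4r)$.

Both $B_i$ and $B_{i+1}$ lie in $B(y_i,7r)$. On the open edges of $B(y_i,7C_0r)$, the weights of $\mathcal E$ are at least $e^{2i}/C_M$. So (1.2) gives
$$\sum_{B_0}(f-a_0)^2\le C_ML^2\mathcal E(f),\qquad (a_i-a_{i+1})^2\le C_ML^{2-d}e^{-2i}\mathcal E(f).$$
Lemma 3.1 with $s=L$, applied at the points of $B_L$, gives
$$a_L^2\le C_ML^{d+1}e^{-2L}\mathcal E(f).$$
Summing the differences, we get $a_0^2\le C_ML^{2-d}\mathcal E(f)$. As $A\subset B_0$, it follows that $\sum_Af^2\le C_ML^2\mathcal E(f)$. By (3.4),
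$$\sum_{y\in A}\mathrm E_y^\lambda T_A\le C_ML^{d+2}.$$

*Regular boxes: conclusion.* The set $A'=\{y\in A:\mathrm E_y^\lambda T_A>aL^2\}$ has at most $C_ML^d/a$ points. Let $x\in\mathcal S_\infty\cap Q_z$. By (3.1) and (1.1), we can choose $a=a(M)$ so that $\mathrm P_x^\lambda[X_{L^2}\in A']\le1/10$. By Lemma 3.3, $\mathrm P_x^\lambda[X_{L^2}\notin A]\le1/10$. Markov's inequality then yields
$$\mathrm P_x^\lambda[T_A>(1+10a)L^2]\le3/10 .$$

During a step of $Y$ that starts in $Q_z$, the walk stays in $A$. Such a step lasts less than $L^2$ with conditional probability at most $1/10$. Fix an integer $k>2(1+10a)$. With probability at least $4/5$, fewer than $k/2$ of the first $k$ such steps are short. On that event, $k$ visits of $Y$ to $Q_z$ force $T_A\ge kL^2/2$.

Hence $Y$ visits $Q_z$ at least $k$ times with probability at most $1/2$, from every starting point in the box. The strong Markov property gives $W_z\le2k$. $\square$

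## 4 Proof of Theorem 1.3

Put $w_z=W_z\mathbf 1\{Q_z\text{ is not good}\}$. The *weight* of a $*$-path is the sum of $w_z$ over its distinct sites.

**Claim 4.1.** *There are numbers $\varepsilon=\varepsilon(\lambda)>0$, tending to $0$ as $\lambda\to0$, and random variables $Z(y)$ with $\|Z(y)\|_{4d}\le\varepsilon$, such that every $*$-path of $m\ge1$ steps from $y$ has weight at most $\varepsilon m+Z(y)$.*

*Proof.* By Proposition 3.6, $w_z$ is at most $C_M\mathbf 1\{Q_z\text{ is not good}\}$ plus the terms containing $D_*(z)$ and $D_s(z)$. We apply Lemma 2.3 to each term and add the results.

By Proposition 3.5, the events $\{Q_z\text{ is not good}\}$ form an $(r,\epsilon)$-family with $\epsilon\to0$. So the first term contributes $C_M\epsilon^\chi\to0$. In case (ii) there are no other terms.

For $D_s$, group the sites $z$ into blocks of side $s^3$. Call a block bad if $D_s(z)$ occurs for one of its sites. By (3.2), this is an $(rs^3,Ce^{-cs})$-family. A $*$-path of $m$ steps projects to a $*$-path of blocks with $m$ steps, and each block has $s^{3d}$ sites. So these terms contribute at most
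$$C_M\sum_{s\ge L}s^{5d+1}e^{4d|\lambda|s}e^{-c\chi s}$$
both to the coefficient of $m$ and to the norm of $Z(y)$. This tends to $0$ as $\lambda\to0$.

The term with $D_*$ is treated in the same way, with blocks of side $L^3$. By (3.2), it contributes $O(L^{-k})$ for every $k$. $\square$

Fix $\lambda$. By Markov's inequality,
$$\mathbb P\Big[\max_{|y|\le2J^2}Z(y)>\varepsilon J\Big]\le CJ^{-2d}.$$
So almost surely, for all large $J$, every $*$-path of $J$ steps starting in $B(0,2J^2)$ has weight at most $2\varepsilon J$. Fix such an environment and $x\in\mathcal S_\infty$.

Call an index $j$ *bad* if $Y_j$ lies in a box that is not good. For large $J$, divide the indices $0,\dots,J^2-1$ into $J$ consecutive groups of size $J$. Condition on the walk up to the start of a group, and apply the strong Markov property at the first visit of $Y$ to each box during the group. The expected number of bad indices in the group is then at most
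$$\sum_zw_z\,\mathrm P^\lambda\big[Y\text{ visits }Q_z\text{ during the group}\,\big|\,\text{past}\big].$$
This is the conditional expectation of the weight of the path of boxes, so it is at most $2\varepsilon J$.

By Azuma's inequality, the probability of more than $3\varepsilon J^2$ bad indices below $J^2$ is at most $e^{-\varepsilon^2J/2}$. By the Borel–Cantelli lemma, the bad indices almost surely have upper density at most $3\varepsilon$.

The increments of $Y_j$ and $\tau_j$ are bounded by $r$ and $L^2$. The law of large numbers for martingales therefore lets us replace them by their conditional means. At indices that are not bad, these means are controlled by (3.3). Since $L^2|\Sigma\lambda|\le CL$, almost surely
$$\limsup_j\Big|\frac{Y_j}{j}-L^2\Sigma\lambda\Big|\le(\delta+CM\varepsilon)L,$$
$$(1-\delta)(1-3\varepsilon)\le\liminf_j\frac{\tau_j}{jL^2}\le\limsup_j\frac{\tau_j}{jL^2}\le1 .$$
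For $\tau_j\le t\le\tau_{j+1}$ we have $|X_t-Y_j|\le r$. Consequently
$$\limsup_{t\to\infty}\Big|\frac{X_t}{t}-\Sigma\lambda\Big|\le C(\delta+M\varepsilon)|\lambda| ,$$
with $C$ independent of $\delta$ and $M$. For small $\lambda$ we have $M\varepsilon\le\delta$. As $\delta$ was arbitrary, Theorem 1.3 follows. $\square$

## 5 Proof of Theorem 1.4

Fix $\kappa\in(0,d-2)$, and let $K$ be large. Write
$$B=B(x,r),\qquad q=K^\kappa,\qquad \theta=K^{2-d}.$$
In this section $P_a$ is the law of the simple random walk on $\mathbb Z^d$ started at $a$.

### 5.1 The Gaussian free field

Let $U=B(x,Kr-1)$ and $\bar f=\mathbb E[f\mid\varphi|_{U^c}]$. The Markov property of the field shows that $\bar f$ is $\mathcal F_{B(x,Kr)}$-measurable and that H(a) holds.

Let $\Pi_A$ be the orthogonal projection onto the closed span of $(\varphi_y)_{y\in A}$. On the span of $(\varphi_y)_{y\in B}$, the operator $\Pi_B\Pi_{U^c}$ has the following matrix. Its $(y,y')$ entry is the probability that the walk from $y$, after first leaving $U$, returns to $B$ and does so at $y'$. The row sums are at most $C\theta$. Hence the restriction of $\Pi_{U^c}$ to this span has norm at most $(C\theta)^{1/2}$.

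Nelson's theorem [Nel] states that the second quantization of an operator of norm $\varrho$ is a contraction from $L^2$ to $L^q$ if $(q-1)\varrho^2\le1$. The map $f\mapsto\bar f$ is the second quantization of the restricted projection, and $q\theta\to0$ as $K\to\infty$. So $\|\bar f\|_q\le\|f\|_2$, which is H(b).

### 5.2 Random interlacements: excursions

Let $\rho=\lfloor(Kr-1)/2\rfloor$, $V=B(x,\rho)$ and $U=B(x,2\rho)$. The number $n$ of trajectories that hit $V$ is Poisson with mean $N=u\,\mathrm{cap}(V)\ge c(Kr)^{d-2}$. From their first visits to $V$ onward, these trajectories are independent simple random walks started from the normalized equilibrium measure [Sz10].

Cut each trajectory at its successive entrances into $V$ and exits from $U$. An *excursion* is the piece from an entrance point $a$ to the next exit point $v$. By the strong Markov property, the excursions are conditionally independent given all their endpoints. Each is a walk from $a$ conditioned to leave $U$ at $v$. The same holds jointly for finitely many boxes whose centers are at mutual distance at least $3Kr$.

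An $\mathcal F_B$-measurable $f$ depends only on the unordered collection of excursions. Define $\bar f$ as its conditional expectation given the endpoints. Then $\bar f$ is a function of the unordered collection of pairs $(a,v)$. This collection can be read off from the maximal segments in $B(x,Kr)$. So $\bar f$ is $\mathcal F_{B(x,Kr)}$-measurable, and H(a) follows from the conditional independence.

The *imprint* of an excursion is its part between its first and last visits to $B$. It is empty if the excursion misses $B$. We write $\asymp$ for comparability with constants that depend only on $d$.

**Lemma 5.1.** *There is a measure $\alpha$ on non-empty imprints, of total mass at most $C\theta$, such that for all possible endpoints $a,v$,*
$$P_a[\text{the imprint is }\xi\mid\text{exit at }v]\asymp\alpha(\xi).$$

*Proof.* By Harnack's inequality, a non-negative harmonic function on $U\setminus B$ takes comparable values on the sphere $\partial V=\{a:|a-x|=\rho\}$.

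Let $\xi$ run from $y$ to $y'$. The probability $P_a[\text{imprint }\xi,\text{ exit at }v]$ is a product of three factors:

1. the probability to enter $B$ at $y$ before leaving $U$;
2. the probability to follow $\xi$ from $y$;
3. the probability, from $y'$, to leave $U$ at $v$ without returning to $B$.

The first factor is harmonic in $a\in U\setminus B$, so it is comparable to a function of $y$ alone.

Let $\beta_a(v)$ be the probability, from $a$, to leave $U$ at $v$ without hitting $B$. It is also harmonic in $a$, so $\beta_a(v)\asymp\beta(v)$ on $\partial V$ for some function $\beta$. Decompose the third factor at the first visit to $\partial V$. This shows that it is comparable to $\beta(v)$ times a function of $y'$.

Thus $P_a[\text{imprint }\xi,\text{ exit at }v]\asymp\alpha(\xi)\beta(v)$ for some $\alpha$. The walk from $a$ hits $B$ with probability at most $C\theta$. Hence $\sum_v\beta(v)\asymp1$ and $\sum_\xi\alpha(\xi)\le C\theta$. Finally, summing over all imprints, including the empty one, gives $P_a[\text{exit at }v]\asymp\beta(v)$. $\square$

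### 5.3 A single trajectory

Consider one of the $n$ trajectories. Let $m\ge1$ be its number of excursions, $\Gamma$ the sequence of their endpoints, and $\Xi$ the sequence of its non-empty imprints. Norms and expectations in this subsection refer to this trajectory.

From an exit point of $U$, the probability of returning to $V$ lies in $[c,1-c]$. Hence
$$\mathbb P[m>j]\le(1-c)^j,\qquad \mathbb P[m=j]\ge c^j .$$
For $\boldsymbol\xi=(\xi_1,\dots,\xi_j)$ with $j\ge1$, Lemma 5.1 gives
$$\mathbb P[\Xi=\boldsymbol\xi\mid\Gamma]\le\binom mjC^j\prod_i\alpha(\xi_i),\qquad \mathbb P[\Xi=\boldsymbol\xi]\ge c^j\prod_i\alpha(\xi_i).\tag{5.1}$$
It also gives $\eta:=\mathbb P[\Xi\ne\emptyset]\le C\theta$.

Fix $s\ge2$ with $(d-2)(1-1/s)>\kappa$, and put $\epsilon=\theta^{1-1/s}$. Then $q\epsilon\to0$ and $q\theta\to0$ as $K\to\infty$.

**Lemma 5.2.** *If $K$ is large, then $\|\mathbb E[f(\Xi)\mid\Gamma]\|_q\le\|f(\Xi)\|_s$ for all $f\ge0$.*

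*Proof.* Assume $\mathbb Ef=1$, and let $Z=\mathbb E[f\mid\Gamma]-1$. Put $g=f-f(\emptyset)$. For $\sigma\in\{2,s\}$ we have $\|g\|_\sigma\le3\|f-1\|_\sigma$, because $\eta\le1/2$. Apply (5.1) and Hölder's inequality to the sequences of each length $j$:
$$|\mathbb E[g\mid\Gamma]|\le\|g\|_\sigma\sum_{j\ge1}\binom mj\big(C\theta^{1-1/\sigma}\big)^j .$$
Also $|\mathbb Eg|\le\|g\|_\sigma\eta^{1-1/\sigma}$. Since $Z=\mathbb E[g\mid\Gamma]-\mathbb Eg$ and $m\ge1$, we get
$$|Z|\le C\|f-1\|_s(e^{C\epsilon m}-1),\qquad |Z|\le C\|f-1\|_2(e^{C\sqrt\theta m}-1).\tag{5.2}$$
On the other side, $y^s\ge1+s(y-1)+c\big((y-1)^2+|y-1|^s\big)$ for $y\ge0$. Therefore
$$\mathbb Ef^s\ge1+c\|f-1\|_2^2+c\|f-1\|_s^s.\tag{5.3}$$

Suppose first that $\|f-1\|_s\le1$. Then $1+|Z|\le e^{C\epsilon m}$ by (5.2). We use Taylor's formula, $\mathbb EZ=0$, the second bound in (5.2), and the exponential tail of $m$:
$$\begin{aligned}\mathbb E(1+Z)^q&\le1+q^2\,\mathbb E\big[Z^2(1+|Z|)^q\big]\\&\le1+Cq^2\theta\|f-1\|_2^2\,\mathbb E\big[m^2e^{C(\sqrt\theta+q\epsilon)m}\big]\\&\le1+Cq^2\theta\|f-1\|_2^2 .\end{aligned}$$
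By (5.3), $(\mathbb Ef^s)^{q/s}\ge1+c(q/s)\|f-1\|_2^2$. This is the larger quantity, because $q\theta$ is small.

Suppose now that $\|f-1\|_s>1$. We have
$$\|e^{C\epsilon m}-1\|_q\le C\epsilon\|m\|_{2q}\|e^{C\epsilon m}\|_{2q}\le Cq\epsilon .$$
So (5.2) gives $\|1+Z\|_q\le1+Cq\epsilon\|f-1\|_s$. By (5.3), $\|f\|_s\ge1+c\|f-1\|_s$. This is again the larger quantity, because $q\epsilon$ is small. $\square$

### 5.4 The number of trajectories

Let $f\in[0,1]$ be $\mathcal F_B$-measurable. Given $n$, the pairs $(\Xi_i,\Gamma_i)$, $i\le n$, are independent and identically distributed. The variable $f$ is a function of the $\Xi_i$, and $\bar f$ is its conditional expectation given the $\Gamma_i$. Since $s\le q$, Lemma 5.2 tensorizes by Minkowski's integral inequality:
$$\mathbb E[\bar f^{\,q}\mid n]\le\mathbb E[f^s\mid n]^{q/s}.\tag{5.4}$$

Let $k$ be the number of non-empty $\Xi_i$, and put $\phi(k)=\mathbb E[f^s\mid k,n]$. This does not depend on $n$. Write $\pi_a$ for the Poisson weights with mean $a$. Unconditionally, $k$ has law $\pi_{N\eta}$. Given $n\ge1$, its law is binomial, and by Stirling's formula
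$$\binom nk\eta^k(1-\eta)^{n-k}=\pi_{n\eta}(k)\,\frac{\pi_{n(1-\eta)}(n-k)}{\pi_n(n)}\le C\pi_{n\eta}(k).$$
The inequality is trivial for $n=0$. Since $\sum_k\pi_a(k)^2/\pi_{a'}(k)=e^{(a-a')^2/a'}$, the Cauchy–Schwarz inequality gives
$$\mathbb E[f^s\mid n]\le C\sum_k\pi_{n\eta}(k)\phi(k)\le C(\mathbb Ef^{2s})^{1/2}\exp\Big(\frac{\eta(n-N)^2}{2N}\Big).$$

We insert this into (5.4) when $n\le2N$, and use $\bar f\le1$ otherwise:
$$\mathbb E\bar f^{\,q}\le C^q\|f\|_{2s}^q\,\mathbb E\Big[\exp\Big(\frac{q\eta(n-N)^2}{2sN}\Big);\,n\le2N\Big]+\mathbb P[n>2N].$$
For $0\le t\le N$ we have $\mathbb P[|n-N|\ge t]\le2e^{-t^2/(3N)}$. As $q\eta$ is small, the expectation on the right is bounded by a constant. Also $\mathbb P[n>2N]\le e^{-N/3}$, and $N/q\ge cr^{d-2}$. Hence
$$\|\bar f\|_q\le C\|f\|_{2s}+e^{-cr^{d-2}} .$$
This is H(b) with $p=2s$, and Theorem 1.4 is proved. $\square$

## Appendix A. Proof of Proposition 1.7

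Let $(H_y)_{y\in\mathbb Z}$ be the stationary renewal concatenation of blocks of the form
$$0,0,1,2,\dots,k,\dots,2,1 .$$
The heights $k\ge1$ are independent and identically distributed, with finite mean and no exponential moment. Put $\gamma_y=H_{y+1}-H_y\in\{0,\pm1\}$.

Between the diagonals $x_1-x_2=y$ and $x_1-x_2=y+1$, give the horizontal edges weight $e^{1+\gamma_y}$ and the vertical edges weight $e^{1-\gamma_y}$. This model is stationary, ergodic and uniformly elliptic.

Take $\lambda=(t,t)$ with $t\ge0$. Let $V_n$ be the difference and $S_n$ the sum of the two coordinates of $X_n$. Then $V$ is a nearest neighbor walk on $\mathbb Z$. Its conductance on the edge $\{y,y+1\}$ is
$$e^{\vartheta H_y}\cosh(t+\gamma_y),\qquad \text{where } e^\vartheta=\frac{\cosh(1+t)}{\cosh(1-t)} .$$
Given $V$, the increments of $S$ are independent signs. Their mean is $\tanh(t+j)$ at a step that changes $H_V$ by $j$.

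Let $t>0$. The walk $V$ is recurrent. Apply the ergodic theorem to the environment seen from $V$, induced on $\{H\le k\}$. Among the visits to $\{H\le k\}$, the limiting proportion of visits to $\{H=0\}$ is at most $C/\mathbb E[e^{\vartheta H_0};H_0\le k]$. This tends to $0$ as $k\to\infty$. So the steps with $j=0$ have density zero. Since $H_y=o(|y|)$, the steps with $j=1$ and $j=-1$ each have density $1/2$. Thus, almost surely,
$$\lim_{n\to\infty}\frac{S_n}{n}=\frac{\tanh(1+t)-\tanh(1-t)}{2}=\frac{t}{\cosh^21}+o(t).$$

For $t=0$, the conditional means sum to $(H_{V_n}-H_{V_0})\tanh1$, which is tight. The conditional variances equal $1$ if $j=0$ and $1/\cosh^21$ otherwise, and the steps with $j=0$ now have positive density. Hence
$$\sigma^2:=(1,1)\Sigma(1,1)^T>\frac1{\cosh^21}.$$
The Einstein relation would require the limit of $S_n/n$ to be $\sigma^2t+o(t)$, so it fails. $\square$
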